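\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\tO}{\widetilde O}
\newcommand{\m}{\mathfrak m}
\newcommand{\pp}{\mathsf p}
\newcommand{\ee}{\mathsf e}

\begin{document}
\title{Unbounded Sobolev trajectories of the NLS-Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}\quad The cubic Schr\"odinger equation on the circle is integrable, and its solutions are bounded in Sobolev spaces. We show that these bounds are lost once the negative Fourier modes are filtered out. For every $1<s<\frac32$, the NLS-Szeg\H{o} equation
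\[
i\partial_tu+\partial_x^2u=\Pi(|u|^2u)
\]
has solutions whose $H^s$ norm tends to infinity. Their data can be taken arbitrarily close in $H^s$ to zero, or to any plane wave. The growth comes from Arnold diffusion, repeated near an infinite sequence of whiskered KAM tori.

\medskip
\noindent\textbf{Keywords}\quad Cubic Schr\"odinger equation, Szeg\H{o} projector, growth of Sobolev norms, Arnold diffusion, KAM theory, Birkhoff normal form

\tableofcontents

\section{Introduction}
Let $\Pi$ be the projector onto the nonnegative Fourier modes on $\mathbb S^1$, and let $H^s_+=\Pi H^s(\mathbb S^1)$. This paper concerns the equation
\begin{equation}\label{eq}
i\partial_tu+\partial_x^2u=\Pi(|u|^2u),\qquad u(t,x)=\sum_{k\ge0}u_k(t)e^{ikx},
\end{equation}
introduced by Sun \cite{Sun}. It is globally well posed in $H^s_+$ for $s\ge\frac12$, and its mass and energy control the $H^1$ norm.

\subsection{Motivation}
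Without $\Pi$, equation \eqref{eq} is the defocusing NLS equation, whose trajectories are bounded in Sobolev spaces \cite{GK}. Without $\partial_x^2$, it is the cubic Szeg\H{o} equation, whose generic trajectories are unbounded \cite{GG}. Sun asked whether the projector changes the long time Sobolev estimates of NLS. He proved that data of size $\epsilon$ remain of size $O(\epsilon)$ for times of order $\epsilon^{-4}$. He also proved that the plane waves $\mathbf e_m=e^{imx}$ are orbitally stable in $H^1$ for all times, and in $H^s$ for times of order $\epsilon^{-2}$.

The question is an instance of Bourgain's problem on unbounded Sobolev trajectories \cite{B2}. Such trajectories were first found for specially designed equations \cite{B1,Hani} and on waveguides \cite{HPTV}. For cubic NLS on $\mathbb T^2$, large finite growth is due to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, and infinite growth was recently obtained by Chen \cite{Chen}. Chen also treated the half-wave equation on the circle \cite{ChenHW}.

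These cascades for cubic equations use nontrivial four-wave resonances, and \eqref{eq} has none. Its quartic normal form is $-\frac12\sum|u_k|^4$, up to a function of the mass. This is the definite twist on which KAM theory for NLS rests \cite{KP,BGR,BP}. It dominates the six-wave interactions and detunes them after a very small exchange of actions. We therefore need a different mechanism.

\subsection{Main results}
\begin{theorem}\label{main}
Let $1<s<\frac32$, $a\in\mathbb C$, $m\in\mathbb N$ and $\epsilon>0$. There is a solution $u\in C(\R,H^s_+)$ of \eqref{eq} such that
\[
\|u(0)-a\mathbf e_m\|_{H^s}\le\epsilon,\qquad\lim_{t\to+\infty}\|u(t)\|_{H^s}=+\infty .
\]
More precisely, there are integers $N_1<N_2<\cdots$ and times $t_j$ such that $N_j^s|u_{N_j}(t)|\ge\frac12$ for all $t\ge t_j$.
\end{theorem}

The case $a=0$ answers Sun's question. The case $a=1$ shows that his global stability of plane waves in $H^1$ fails immediately above $H^1$. The scaling $u\mapsto\nu u(\nu^2t,x)$ shows that no amount of dispersion prevents the growth.

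\begin{cor}
Theorem \ref{main} holds for $i\partial_tu+\nu^2\partial_x^2u=\Pi(|u|^2u)$, for every $\nu>0$.
\end{cor}

\begin{rem}
The datum depends on $s$, and we obtain no rate of growth. The case $s\ge\frac32$ remains open; see Section \ref{comparison}.
\end{rem}

The proof is an induction. Near a KAM torus we excite two finite groups of high modes. The first consists of six modes and forms a \emph{pendulum}. The second, the \emph{packet}, has much higher frequencies and much smaller amplitudes. It carries a chain of six-wave resonances. Each turn of the pendulum around its separatrix slightly changes the actions of the packet. Polynomially many well timed turns bring the $H^s$ norm of the packet from almost $0$ to about $1$. The pendulum then converges to its saddle, so the solution converges to a new KAM torus, where the construction can start again.

As in \cite{Chen}, each stage creates one persistent Fourier coefficient and is then attached to the history of the earlier stages. The diffusion mechanism is Arnold's \cite{Arnold}, and our shadowing argument is a version of the method of windows \cite{GL}. Transition chains in infinite dimension appear in \cite{GGMP,GiG}. Six-wave pendulums appear in \cite{GT}, unstable KAM tori on the circle in \cite{GV}, and sequences of tori of increasing dimension in \cite{P2,BGR,BP}.

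In Section \ref{tori} we define the tori and reduce Theorem \ref{main} to a single stage. Section \ref{nf} computes a normal form near a torus, and Section \ref{diff} constructs the diffusing solution. Section \ref{comparison} explains the difference with NLS. The KAM theorem is proved in the Appendix.

\section{Admissible tori}\label{tori}
Fix $1<s<\frac32$. The measure on $\mathbb S^1$ is normalized, and $Q=\|u\|_{L^2}^2$. Replacing $u$ by $e^{2iQt}u$, we work with
\begin{equation}\label{gauged}
i\partial_tu=-\partial_x^2u+\Pi(|u|^2u)-2Qu,\qquad H=\|\partial_xu\|_{L^2}^2+\tfrac12\|u\|_{L^4}^4-Q^2 .
\end{equation}
By the symmetry $u\mapsto\overline{u(-t,-x)}$, it suffices to obtain the growth as $t\to-\infty$.

\subsection{The functional setting}
We use coordinates $\theta\in\mathbb T^n$, $y\in\R^n$ and $z=((z_k)_{k\in\mathcal A},w^+,w^-)\in\ell^1$. Here $\mathcal A\subset\mathbb N$ is cofinite, $z_k\in\mathbb C$ and $w^\pm\in\R^d$. The symplectic structure is such that
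\[
H_2=\omega\cdot y+\sum_k\Omega_k|z_k|^2+\sum_i\Lambda_iw_i^+w_i^-
\]
generates $\dot\theta=\omega$, $i\dot z_k=\Omega_kz_k$, $\dot w_i^\pm=\pm\Lambda_iw_i^\pm$.

A \emph{monomial} is a product of $e^{-i\nu\cdot\theta}$, of factors $y_j$, and of \emph{normal factors} $z_k,\bar z_k,w_i^\pm$. Its \emph{order} counts each $y_j$ twice and each normal factor once. Under $H_2$ it evolves like $e^{-i\mathcal Dt}$, and $\mathcal D\in\mathbb C$ is its \emph{divisor}. \emph{Mass} and \emph{momentum} are additive. They equal $(1,k)$ for $z_k$ and $u_k$, $(-1,-k)$ for $\bar z_k$, $(0,0)$ for $y$ and $w^\pm$, and $(\mathbf m\cdot\nu,\mathbf k\cdot\nu)$ for $e^{-i\nu\cdot\theta}$, where $\mathbf m,\mathbf k\in\Z^n$ are given.

A function is \emph{invariant} if its monomials have zero mass and momentum. It is \emph{regular} if, for some $\varrho>0$,
\[
\|F\|_\varrho=\sum_{\nu,j,l}e^{\varrho|\nu|}\varrho^{2|j|+l}\|F_{\nu,j,l}\|<\infty .
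\]
Here $F_{\nu,j,l}$ is the symmetric $l$-linear form in the normal factors which multiplies $e^{-i\nu\cdot\theta}y^j$, and its norm is the supremum of its entries. In a Poisson bracket of invariant functions, momentum determines the contracted index up to boundedly many choices. Hence
\begin{equation}\label{bracket}
\|\{F,G\}\|_{\varrho'}\lesssim(\varrho-\varrho')^{-C}\|F\|_\varrho\|G\|_\varrho,\qquad\varrho/2\le\varrho'<\varrho\le1 .
\end{equation}

All our changes of variables are symplectic, regular in the same sense, and respect mass and momentum. Let $F$ be such a map, or the vector field of a regular invariant function. The output index is the sum of the input momenta. So Young's inequality gives, on a smaller $\ell^1$ domain,
\begin{equation}\label{tame}
\|dF\cdot Y\|_{H^s}\lesssim\|Y\|_{H^s}+\|z\|_{H^s}\|Y\|_{\ell^1}.
\end{equation}
The constant is polynomial in $\|F\|_\varrho$, $\varrho^{-1}$ and $|\mathbf k|$. Terms of higher order gain the corresponding powers of $|y|+\|z\|_{\ell^1}$. Identities involving $H_2$ are understood for smooth $z$, and conjugacies of flows extend by density.

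\subsection{Definition and persistence}
\begin{defn}
Let $\Phi$ be a change of variables from a neighbourhood of $\{y=z=0\}$ onto an open subset of $\ell^1(\mathbb N)$. The torus $\T=\Phi(\{y=z=0\})$ is admissible if the following hold.
\begin{itemize}
\item[(A1)] $H\circ\Phi=\mathrm{const}+H_2+P$, where $P$ is regular, invariant and of order $\ge3$. Its terms of order $3$ do not contain $y$. The twist, that is the mean of $\partial_y^2P(\theta,0,0)$, is invertible.
\item[(A2)] The $\Lambda_i$ are positive, $\Omega_k-k^2$ is bounded, and $|\partial u_k/\partial z_k-1|\le\frac12$ on $\T$ for large $k$.
\item[(A3)] For some $\gamma>0$, $\tau\ge1$, the following numbers have modulus at least $\gamma\langle\nu\rangle^{-\tau}$: the numbers $\nu\cdot\omega+j$ with $\nu\ne0$, $j\in\Z$; and the divisors of the invariant monomials with at most two normal factors, other than $y^j$, $y^j|z_k|^2$, $y^jw_i^+w_i^-$.
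\end{itemize}
\end{defn}

Since $Q$ generates phase rotations, $Q=\mathrm{const}+\mathbf m\cdot y+\sum|z_k|^2$ in such coordinates.

\begin{lem}\label{plane}
If $Q_0>0$ is Diophantine, then the circle $\{\sqrt{Q_0}e^{-i\theta}\mathbf e_m\}$ is admissible.
\end{lem}
\begin{proof}
Set $u_m=\sqrt{Q_0+y}\,e^{-i\theta}$ and $u_k=z_k$ for $k\ne m$. The part of order $2$ of $H$ is
\[
(m^2-Q_0)y+\sum k^2|z_k|^2+2Q_0\sum_{j=1}^m\mathrm{Re}(e^{2i\theta}z_{m+j}z_{m-j}).
\]
The flow of a suitable combination of the functions $\mathrm{Im}(e^{2i\theta}z_{m+j}z_{m-j})$ diagonalizes it. The only monomials to check in (A3) are then $e^{2i\theta}z_{m+j}z_{m-j}$ and their conjugates, with divisors $\pm2\sqrt{j^4+2Q_0j^2}$. No invariant monomial is linear in $z$, and the twist is $-1$.
\end{proof}

We need a KAM theorem with polynomial dependence on the constants.

\begin{prop}\label{kam}
Given $n,d$, there is $c>0$ such that the following holds for $M\ge1/c$ and $\epsilon\le M^{-1/c}$. Let $H_2+P+R$ be invariant, holomorphic in a parameter $\alpha\in\mathbb C^n$, $|\alpha|\le1/M$, and real for real $\alpha$. Assume that $P$ has order $\ge3$, that its terms of order $3$ do not contain $y$, and that
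\[
|\mathbf k|,\ |\omega|,\ |\Lambda_i|,\ |\Omega_k-k^2|,\ \|P\|_{1/M}\le M,\qquad\|R\|_{1/M}\le\epsilon .
\]
Assume that each number $\mathcal D(\alpha)$ listed in (A3) satisfies, on the whole real ball, either $|\mathcal D|\ge1/M$ or $|\partial_e\mathcal D|\ge\langle\nu\rangle/M$ for one unit vector $e$. The second alternative is used only for real $\mathcal D$.

Then, for some real $|\alpha|\le\epsilon^c$, a change of variables transforms the Hamiltonian into $\mathrm{const}+H_2'+P'$, where $H_2'$ satisfies (A3) and $P'$ has the same form as $P$. This change is $\epsilon^c$-close to the identity in $\|\cdot\|_{1/2M}$. The frequencies and $P$ change by at most $\epsilon^c$.
\end{prop}

\subsection{Unstable fibres}
Let $W^u(\T)$ be the set of solutions $u\in C(\R,H^s_+)$ such that $\|u(t)-u^\circ(t)\|_{\ell^1}$ decays exponentially as $t\to-\infty$, for some solution $u^\circ$ on $\T$.

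\begin{lem}\label{fibre}
Let $\T$ be admissible and $0<c<\min\Lambda_i$. There are $\rho_0,C>0$ with the following property. Let $W=(\theta,y,z)$ be a solution on $t\le0$ with $|y|+\|z\|_{\ell^1}\le\rho_0$ and $\|z\|_{H^s}\le2$. Let $a\in\R^d$, $|a|\le\rho_0$. Then there is a solution $W+Y$ such that the $w^+$ component of $Y(0)$ is $a$ and
\[
\|Y(t)\|_{H^s}\le C|a|e^{ct},\qquad t\le0 .
\]
Any solution with the same $a$ and with $\|Y(t)\|_{\ell^1}\le\rho_0e^{ct}$ coincides with it. The value $Y(0)$ depends continuously in $H^s$ on $(W(0),a)$. If $W$ lies on $\T$, the other components of $Y(0)$ are at most $C|a|^2$. For $c=\frac12\min\Lambda_i$, the constants $C,\rho_0^{-1}$ are polynomial in $c^{-1},\|P\|_\varrho,\varrho^{-1},|\mathbf k|$.
\end{lem}
\begin{proof}
On $\T$, the only nonzero block of the differential of the vector field of $P$ is $\partial\dot\theta/\partial y$. By \eqref{tame}, this field has Lipschitz constant $O(b+\rho_0/b^2)$ in the norm $b|\theta|+|y|+\|z\|_{\ell^1}+b^2\|z\|_{H^s}$, on the region considered. Choose $b$ and then $\rho_0$ small.

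Write Duhamel's formula for $Y$, starting from $0$ for $w^+$ and from $-\infty$ for the other components. It defines a contraction for the weight $e^{-ct}$, also if the $H^s$ term is dropped from the norm. This gives existence, uniqueness and the bounds. Continuity follows by comparing two fixed points with the weight $e^{-ct/2}$, since $W(t)$ depends continuously on $W(0)$ on bounded intervals.
\end{proof}

\subsection{Reduction to one stage}
Sections \ref{nf} and \ref{diff} prove the following statement.

\begin{prop}\label{stage}
Let $\T$ be admissible and $0<\eta<1$. There are an admissible torus $\T'$, an integer $N>1/\eta$ with $N^s|u_N|>\frac12$ on $\T'$, and a solution $\tilde u\in W^u(\T')$ which satisfies, in the coordinates of $\T$,
\[
\sup_{t\le0}\,(|y|+\|z\|_{\ell^1})\le\eta,\qquad\sup_{t\le0}\|z\|_{H^s}\le2,\qquad\|z(0)\|_{H^s}\le\eta .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
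Suppose that $u\in W^u(\T)$ satisfies
\begin{equation}\label{retain}
\inf_{t\le-t_i}N_i^s|u_{N_i}(t)|>\tfrac12,\qquad1\le i\le j .
\end{equation}
We construct $u'\in W^u(\T')$, with $u'(0)$ arbitrarily close to $u(0)$ in $H^s$, which satisfies \eqref{retain} for $i\le j+1$.

After a translation in time, $u=u^\circ+Y$ in coordinates, with $Y$ given by Lemma \ref{fibre} for some $c$ and $a$. Apply Proposition \ref{stage} with $\eta\to0$. Along a sequence, $\tilde u_\eta(0)$ converges to a point of $\T$. The flow on $\T$ is minimal and the equation is well posed. We may therefore translate $\tilde u_\eta$ forward in time so that $\tilde u_\eta(0)\to u^\circ(0)$ in $H^s$, while $\sup_{t\le0}(|y|+\|z\|_{\ell^1})$ still tends to $0$ and the $H^s$ bound is kept.

Let $u'=\tilde u_\eta+Y_\eta$ be given by Lemma \ref{fibre} with the same $a$. Then $u'\in W^u(\T')$, and $u'\to u$ in $H^s$ on bounded time intervals. Moreover
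\[
\mathrm{dist}_{\ell^1}(u'(t),\T)\le Ce^{ct}+o(1)\qquad\text{uniformly in }t\le0 .
\]
The strict inequalities \eqref{retain} hold on $\T$, which is the $\alpha$-limit set of $u$. So they hold for $u'$ when $\eta$ is small. The inequality for $N_{j+1}=N$ follows from convergence to $\T'$.

Start from a circle of Lemma \ref{plane} passing near $a\mathbf e_m$, and iterate with summable changes of the datum. By continuity of the flow, the limiting solution satisfies $N_j^s|u_{N_j}(t)|\ge\frac12$ for all $j$ and all $t\le-t_j$.
\end{proof}

\section{The normal form near an admissible torus}\label{nf}
Fix $\T$ and $\eta$. We may assume that $\eta$ is small.

\subsection{Identifying the resonances}
Given parameters $c,c',g,t$, put $\bar c=\frac{c+c'}2$, $g'=c'-c-g$ and
\begin{equation}\label{step}
a,a'=\bar c+tg'\pm\tfrac g2,\qquad b,b'=\bar c-tg\pm\tfrac{g'}2 .
\end{equation}
Then $a+b+c=a'+b'+c'$ and $a^2+b^2+c^2=a'^2+b'^2+c'^2$. Every real solution of these equations with $c\ne c'$ is of this form. We call it a \emph{step}, with \emph{inputs} $a,b,c$ and \emph{outputs} $a',b',c'$. Its vector $\ell$ equals $1$ at the outputs and $-1$ at the inputs. A \emph{chain} of length $r$ consists of $r$ steps with $(c,c')=(c_{i-1},c_i)$ and otherwise independent parameters.

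We use three independent chains. The pendulum has one step $\ell_*$. The packet consists of a chain $\ell_1,\dots,\ell_r$ and a separate step $\ell_0$, the reservoir. Let $\Gamma$ be the lattice generated by these vectors. They are independent, and every nonzero element of $\Gamma$ other than $\pm\ell_*,\pm\ell_i$ has $\ell^1$ length at least $10$. For an integer vector $\mu$ indexed by the modes, define the polynomials in the parameters
\[
\pp(\mu)=\sum\mu_kk,\qquad\ee(\mu)=\sum\mu_kk^2 .
\]

\begin{lem}\label{comb}
Let $j\in\{0,1,2\}$. If $j\ee(\mu)-\pp(\mu)^2\ge0$ for all real parameters, then $\mu$ is, modulo $\Gamma$, a sum of at most $j$ basis vectors.
\end{lem}
\begin{proof}
A \emph{route} in a chain consists of an unshared input of step $i$, the modes $c_i,\dots,c_{i'-1}$, and an unshared output of step $i'\ge i$. The configuration equal to $1$ on a route and $0$ elsewhere is a limit of configurations \eqref{step}. To see this, perturb the $c_i$ to make them distinct. If $c$ and $c'$ are both near $1$, take $g=|c'-c|^{1/2}$ and $t=\bar c/g$. In every other step, use a solution whose outputs are a permutation of its inputs.

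At this configuration, the hypothesis says that the sum of $\mu$ over the route lies in $[0,j]$. The configuration identically equal to $1$ gives $\sum\mu_k\le j$. In each chain, set $n_0=0$ and
\[
n_i=\min(\mu_{a_i},\ \mu_{b_i},\ n_{i-1}+\mu_{c_{i-1}}).
\]
The entries of $\mu+\sum n_i\ell_i$ at the inputs are nonnegative by definition. Its other entries are sums of $\mu$ over routes, so they are nonnegative too. Their total is at most $j$.
\end{proof}

We now specify a small open set of parameters. For the pendulum, $(\bar c,g,g',t)$ is near $(10,9,-8,1)$. The pairs $\{a,a'\}$, $\{b,b'\}$, $\{c,c'\}$ are then centred near $2$, $1$, $10$.

For the main chain, take a small $\eta_1$ and parameters near
\[
c_r=1,\qquad c'-c=\eta_1^2\bar c,\qquad g=\eta_1\bar c,\qquad t=\eta_1^{-1}-1,
\]
with $r$ so large that $c_0<\eta_1$. Then $(a,a',b,b')=\eta_1\bar c\,\big((\frac52,\frac32,\frac12,\frac32)+O(\eta_1)\big)$. These modes are positive, $a+b<c'$, and $\gamma_i:=\sum_k(\ell_i)_kk^{-2}\ne0$. The sum of $k^{2s}$ over all the modes $a_i,a_i',b_i,b_i'$ is $O(\eta_1^{2s-2})$. The reservoir is a step of the same shape, at a scale so small that $|\gamma_0|>2\sum_{i\ge1}|\gamma_i|$.

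Let $\iota$ equal $\eta_1/r$ at $c_1,\dots,c_r$, and $2$ at the other modes of the packet. The vectors
\begin{equation}\label{path}
\iota(t,t_0)=\iota+t(\ell_1+\dots+\ell_r)+t_0\ell_0,\qquad0\le t\le1,\quad|t_0|\le1,
\end{equation}
have positive entries. Since $s>1$, we can fix $\eta_1$ and the open set so that
\begin{equation}\label{weight}
\Big|\sum_kk^{2s}\iota_k(t,t_0)-t\Big|\le\eta^2/4 .
\end{equation}

Fix an odd integer $\kappa$ with $\kappa(3-2s)>2$. We shall then choose a large odd integer $\beta$, and after it a large integer $q$. For a large integer $L$, put
\[
K=L^\kappa,\qquad\lambda=L^\beta,\qquad\Delta_*=L^2K^{-3},\qquad\Delta=\lambda^{-2s},\qquad\sigma=\lambda\sqrt\Delta=\lambda^{1-s}.
\]
The actions of the pendulum will be of size $\Delta_*$, and those of the packet of size $\Delta$. Note that $K^{2s}\Delta_*\to0$ and $\lambda^{-1}\le\sigma^2$.

Multiply the modes of the packet by $\lambda$, so that now $|\gamma_i|\simeq\lambda^{-2}$. Replace the parameters of the pendulum by $(K\bar c,Lg,Lg',tK/L)$. The pendulum then consists of three pairs at scale $K$, with gaps of size $L$. Every mode is an odd polynomial in $L$. Let $S$ be the set of all these modes.

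\begin{lem}\label{generic}
There are rational parameters in the open set, and infinitely many $L$, such that the modes are distinct positive integers and the following hold for $|\mu|\le q$.
\begin{itemize}
\item[(G1)] If $j\in\{0,1,2\}$ and $j\ee(\mu)-\pp(\mu)^2$ is a square, possibly zero, then $\mu$ is a sum of at most $j$ basis vectors modulo $\Gamma$.
\item[(G2)] Let $\mu\ne0$ be supported on the packet. Then $|\sum\mu_kk^{-2}|\simeq\lambda^{-2}$. If also $\sum\mu_k=0$, $\pp(\mu)=b-a$ and $\ee(\mu)=b^2-a^2$, with distinct positive $a,b\notin S$, then $a,b\simeq\lambda$ and $|\sum\mu_kk^{-2}+a^{-2}-b^{-2}|\simeq\lambda^{-2}$.
\end{itemize}
\end{lem}
\begin{proof}
The expressions in (G2) are rational functions of the parameters, homogeneous in $\lambda$. Translating the packet by $x$ also translates $a$ and $b$ by $x$. Their poles in $x$ show that they do not vanish identically, unless $a$ and $b$ are identically modes of the packet. So (G2) holds on a dense open set.

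We use Hilbert's irreducibility theorem in the following form \cite[Ch.~9]{Lang}. Given finitely many non-squares in $\mathbb Q[X_1,\dots,X_l]$, the rational points where none takes a square value are dense in $\R^l$. If $l=1$, they include infinitely many positive integers.

Apply this first at $L=1$, to those polynomials $j\ee(\mu)-\pp(\mu)^2$ which take a negative value. For the resulting parameters they are non-squares in $\mathbb Q[L]$. Apply it again, with $L$ a multiple of a common denominator. Lemma \ref{comb} gives (G1). The case $j=0$ shows that the modes are distinct.
\end{proof}

\noindent\textbf{Conventions.} From now on $L\to\infty$. Implicit constants may depend on everything except $L$.
\begin{itemize}
\item $\tO(X)$ means $O(L^CX)$, with $C$ independent of $\beta$ and $q$. We take $\beta$ so large that the finitely many quantities $\tO(\sigma)$ below are $O(L^{-1})$.
\item \emph{Moderate} means $O(L^C)$, with $C$ independent of $q$.
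\item \emph{Negligible} means $O(L^{-C(q)})$, with $C(q)\to\infty$ as $q\to\infty$.
\end{itemize}

\subsection{The Birkhoff normal form}
Write $z=(\xi,\zeta,z')$. Here $\xi$ and $\zeta$ collect the $z_k$ of the pendulum and of the packet. The remaining normal variables $z'$, including $w^\pm$, are called \emph{exterior}. For a monomial, $\mu$ denotes the exponent of $(\xi,\zeta)$ minus that of $(\bar\xi,\bar\zeta)$. We shall use
\begin{equation}\label{rough}
\Omega_k=k^2+O(1/k).
\end{equation}
This follows from Step 1 in the proof of Proposition \ref{coeff}, which at $y=z=0$ uses only (A1)--(A3).

\begin{prop}\label{birk}
There is a change of variables, tangent to the identity in $z$ on $\T$ and bounded uniformly in $L$, after which
\begin{equation}\label{normal}
H=\mathrm{const}+H_2+Z(y,\xi,\zeta)+B(y,\xi,\zeta)[z',z']+O(z'^3)+R .
\end{equation}
Here $R$ is a sum of terms of order $>q$ and of a term $O(L^{-\infty})$. The terms $Z$ and $B[z',z']$ are polynomials with bounded coefficients, of orders between $4$ and $q$. Their monomials, which we call resonant, are independent of $\theta$ and of two types:
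\begin{itemize}
\item $\mu\in\Gamma$, and the exterior factor is $1$, $|z_a|^2$ or $w_i^+w_i^-$;
\item the exterior factor is $z_a\bar z_b$ with $a\ne b\in S'$, and $|\mu|\ge4$, $\pp(\mu)=b-a$, $\ee(\mu)=b^2-a^2$.
\end{itemize}
The set $S'$ has bounded cardinality and lies in $[L^{1/4},O(\lambda^2)]$.
\end{prop}
\begin{proof}
Consider an invariant monomial of order $\le q$, with at most two exterior factors and $|\nu|\le L^{1/(8\tau)}$. We claim that it is resonant or that $|\mathcal D|\ge\frac\gamma2\langle\nu\rangle^{-\tau}$. Give $w^\pm$ the index $0$. Observe that a nonzero polynomial in $L$, without constant term and with coefficients $O(L^{1/4})$ of bounded denominator, has modulus $\gtrsim L$.

\emph{Case 1: all exterior indices are $\le2L^{1/4}$.} Momentum gives $\pp(\mu)=O(L^{1/4})$. So $\pp(\mu)=0$, and $\mu\in\Gamma$ by (G1). Deleting the factors $\xi,\zeta$ leaves an invariant monomial and changes the divisor by $O(1/L)$. The claim follows from (A3).

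\emph{Case 2: all exterior indices are $\ge L^{1/4}$.} By \eqref{rough}, $\mathcal D=\nu\cdot\omega+j+O(L^{-1/4})$, where $j$ is the signed sum of the squares of the indices. By (A3), we may assume $\nu=0$ and $j=0$.

A single exterior factor $\bar z_b$ gives $\sum\mu_k=1$ and $\ee=\pp^2$. Two factors $\bar z_a\bar z_b$ give $\sum\mu_k=2$ and $2\ee-\pp^2=(a-b)^2$. In both cases (G1) forces $b\in S$, which is impossible. Up to conjugation, this leaves $z_a\bar z_b$. If $a=b$, then $\mu\in\Gamma$. Otherwise $\mu$ determines $a$ and $b$, and we put them in $S'$. In that case $|\mu|\ge4$, because four-wave resonances are trivial.

\emph{Case 3: one factor is $\bar z_b$ with $b>2L^{1/4}$, and the other has index $<L^{1/4}$.} Then $b=\pp+j$ with $|j|<2L^{1/4}$, so $\pp\ne0$, and
\[
\mathcal D=\ee-\pp^2-2j\pp+O(L^{1/2}).
\]
Since $\ee-\pp^2$ is even in $L$ and $\pp$ is odd, this polynomial vanishes only if $\ee=\pp^2$ and $j=0$. Then (G1) would give $b\in S$. Hence $|\mathcal D|\gtrsim L$.

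This proves the claim. Remove the nonresonant monomials just considered by successive Lie transforms, at orders $3,\dots,q$. The bounds follow from \eqref{bracket}. Harmonics $|\nu|>L^{1/(8\tau)}$ contribute $O(L^{-\infty})$.
\end{proof}

The bounds for the terms of order $4$ depend only on $\T$.

\subsection{The coefficients of the normal form}
We work at two levels. At \emph{level 0}, the background variables are $(\theta,y)$. At \emph{level 1}, they are $(\theta,y,\xi)$, and $O$ stands for $\tO$.

Functions of the background are Taylor expanded in $y$, or in $(y,\xi)$. Estimates hold for each coefficient, in $C^\infty(\mathbb T^n)$. Identities hold up to $O(L^{-\infty})$ and up to terms of total order $\ge q-1$. These errors are negligible for $|y|+|\xi|^2\lesssim\Delta_*$.

Let $X$ be the derivative along the flow of $H_2+Z$ on the background. For an invariant function $f$, let $[f]$ be its resonant part, which is an average over angles. Then $[\,\cdot\,]$ commutes with $X$. By the divisor bound above and induction on the order, $X$ has a bounded inverse on invariant functions with $[f]=0$. At level 0, $X[f]=0$.

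Expand $u=\sum_\m U_\m\,\m$ in monomials $\m$ of the other variables, so that $U_1$ is the background. Put
\[
V=2|U_1|^2-2\|U_1\|_{L^2}^2,\qquad\C=\tfrac14\|V\|_{L^2}^2=\|U_1\|_{L^4}^4-\|U_1\|_{L^2}^4 .
\]
In this subsection, $\Omega_k$ is the coefficient of $|z_k|^2$ in \eqref{normal}, as a function of the background. For a step with inputs $k_1,k_2,k_3$ and outputs $k_1',k_2',k_3'$, let $h$ be the coefficient of $\prod z_{k_i}\bar z_{k_i'}$. Define
\begin{equation}\label{h0}
h^0=2\sum_{\substack{i<j,\ l\\k_i+k_j<k_l'}}\frac1{(k_l'-k_i)(k_l'-k_j)} .
\end{equation}
All terms are positive, and there is at least one since $a+b<c'$. Thus $h_*^0\simeq K^{-2}$ for the pendulum and $h_i^0\simeq\lambda^{-2}$ for the packet.

\begin{prop}\label{coeff}
The coordinates of Proposition \ref{birk} can be chosen so that the following hold.
\begin{itemize}
\item[(i)] $\Omega_k=k^2+k^{-2}[\C]+O(k^{-3})$, at level 0 for $k\in S\cup S'$, and at level 1 for $k$ in the packet. At level 1 it also holds for $k\in S'$, $k\gtrsim\lambda$, up to a term $X[f]$.
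\item[(ii)] At level 0, $\partial\Omega_k/\partial|z_l|^2=-\delta_{kl}+o(1)$ for $k\in S\cup S'$, $l\in S$. The left side means the coefficient of $|z_l|^2z_k$ in $i\dot z_k$.
\item[(iii)] $h_*=h_*^0+o(K^{-2})$ at level 0, and $h_i=h_i^0+\tO(\lambda^{-3})$ at level 1.
\end{itemize}
\end{prop}
\begin{proof}
Let $\pp_\m$, $\ee_\m$, $\Omega_\m$ be the signed sums of $k$, $k^2$, $\Omega_k$ over the factors of $\m$. Write $U_\m=e^{i\pp_\m x}f_\m$. By conservation of momentum, $f_\m$ and any fixed number of its derivatives are $O(1)$. So $\Pi$ acts as the identity when $\pp_\m$ is large and positive, and $U_\m$ vanishes when $\pp_\m$ is large and negative. The errors decay faster than any power. Equation \eqref{gauged} gives
\begin{equation}\label{hier}
(iX+\Omega_\m+\partial_x^2)U_\m-\Pi\big(VU_\m+U_1^2\overline{U_{\bar\m}}\big)=S_\m-T_\m .
\end{equation}
Here $S_\m$ is the sum of $\Pi(U_{\m_1}\overline{U_{\bar\m_2}}U_{\m_3})$ over $\m_1\m_2\m_3=\m$ with all $\m_i\ne\m$. The term $T_\m$ comes from the dependence of $Q$ and of the normal form on the variables in $\m$.

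\emph{Step 1: linear terms.} Let $\m=z_k$, with $k$ as in (i). Then $T_\m=0$. Indeed, a term $z_a\bar z_b$ of $B$ without factor $\zeta$ contains $\xi$ and has $a+b\lesssim K^2$. With $D=-i\partial_x$ and $\Omega'=\Omega_k-k^2$, equation \eqref{hier} becomes
\[
2kDf=(iX+\Omega'-D^2-V)f .
\]
Let $\langle\cdot\rangle$ be the mean in $x$, $f_0=\langle f\rangle$ and $W=D^{-1}V$. We get $f-f_0=O(1/k)$ and $(iX+\Omega')f_0=\langle Vf\rangle=O(1/k)$. Iterating,
\[
f=f_0\Big(1-\frac W{2k}+\frac1{4k^2}D^{-1}(-iXW+D^2W+VW)\Big)+O(k^{-3}).
\]
Since $\langle VW\rangle=\langle VW^2\rangle=0$, this gives
\[
(iX+\Omega')f_0=k^{-2}\Big(\C+\frac i8X\langle W^2\rangle\Big)f_0+O(k^{-3}),
\]
where $W^2$ is real.

By (A2) we may write $f_0=e^g$. The nonresonant part of the last identity gives $g=[g]+O(k^{-2})$. Since the coordinates are symplectic, $\langle|f|^2\rangle=1$, so $\mathrm{Re}\,g=O(1/k)$. The real part of the resonant part gives
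\[
\Omega'=X\,\mathrm{Im}[g]+k^{-2}[\C]+O(k^{-3}).
\]
On $\T$ this proves \eqref{rough}. After a constant rotation of each $z_k$, we have $f=1+O(1/k)$ on $\T$.

Now compose with the time-one flow of $\sum\mathrm{Im}[g_k]|z_k|^2$, first for the pendulum at level 0, and later for the packet at level 1. This Hamiltonian is resonant, so the form \eqref{normal} is preserved. In the new coordinates $\mathrm{Im}[g_k]=0$. This proves (i), and also
\begin{equation}\label{fk}
f_{z_k}=1+O(1/k),\qquad k\in S .
\end{equation}
If $\pp_\m=k$, the $L^2$ product of \eqref{hier} with $U_{z_k}$ yields
\begin{equation}\label{test}
(iX+\Omega_\m-\Omega_k)\big[(U_\m|U_{z_k})\big]=\big[(S_\m-T_\m|U_{z_k})\big].
\end{equation}

\emph{Step 2: the twist.} Let $\m'$ be $z_kz_l$, or $z_k\bar z_l$ with $k\ne l$, or the conjugate of one of these. Then $1+|\pp_{\m'}|=o(|\ee_{\m'}-\pp_{\m'}^2|)$, so \eqref{hier} gives $f_{\m'}=o(1)$.

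Now take $\m=|z_l|^2z_k$. Let $\phi$ be the coefficient of $|z_l|^2$ in $|u|^2$. The formula for $Q$ gives $\langle\phi\rangle=1$. We find
\[
S_\m=\big(2\phi-\delta_{kl}|U_{z_k}|^2\big)U_{z_k}+o(1),\qquad
T_\m=\Big(2+\frac{\partial\Omega_k}{\partial|z_l|^2}+i\partial_y\Omega_l\cdot\partial_\theta\Big)U_{z_k}.
\]
We have $|U_{z_k}|^2=1+o(1)$ and $\partial_y\Omega_l=o(1)$. The left side of \eqref{test} vanishes. This proves (ii).

\emph{Step 3: six waves.} Take $\m=z_{k_1}z_{k_2}z_{k_3}\bar z_{k_1'}\bar z_{k_2'}$ and $k=k_3'$, so that $T_\m=hU_{z_k}$. The time-one flow of $2\mathrm{Re}(\chi\m\bar z_k)$, with $\chi=[\chi]$, changes $U_\m$ by $-i\chi U_{z_k}$. It does not change terms of lower degree. So we can arrange $[(U_\m|U_{z_k})]=0$, and then $h=[(S_\m|U_{z_k})]$. We make both normalizations at level 0 before those at level 1.

Let $\m'$ be a factor of $\m$ or $\bar\m$ of degree $2$, $3$ or $4$. Then $T_{\m'}=0$, and $\pp_{\m'}\ne0$ by (G1). We claim that $|\ee_{\m'}-\pp_{\m'}^2|\gtrsim E$, where $E=\lambda^2$ for the packet and $E=LK$ for the pendulum.

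For the packet this is (G1). For the pendulum, let $n_i\in\{0,\pm1\}$ be the mass of $\m'$ in the pair centred at $KP_i$. The coefficient of $K^2$ is $\sum n_iP_i^2-(\sum n_iP_i)^2$. Near $P=(2,1,10)$, it vanishes only if $(n_i)$ is zero or a basis vector. In the first case $\m'$ consists of one or two pairs, so $|\ee_{\m'}|\simeq LK$ and $|\pp_{\m'}|\simeq L$. In the second case $\m'=z_a\bar z_bz_c$ consists of a pair and one other mode, and
\[
\ee_{\m'}-\pp_{\m'}^2=-2(a-b)(c-b).
\]
This proves the claim.

Equation \eqref{hier} can therefore be solved by iteration. Each iteration gains $1/L$ for the pendulum and $1/\lambda$ for the packet. We obtain $f_{\m'}=O(E^{-1})$ in degree $2$ and $f_{\m'}=O(E^{-2})$ in degree $4$. In degree $3$, \eqref{fk} gives
\[
f_{z_a\bar z_bz_c}=-\frac{\mathbf 1_{a+c>b}}{(a-b)(c-b)}+O\Big(\frac1{E^2}+\frac1{Ek}\Big),
\]
and the other sign patterns are $O(E^{-2})$. So only the products of degrees $(3,1,1)$ matter in $S_\m$, and
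\begin{equation}\label{tree}
h=-2\sum_{i<j}\sum_l\frac{\mathbf 1_{k_i+k_j>k_l'}}{(k_i-k_l')(k_j-k_l')}+O\Big(\frac1{E^2}+\frac1{Ek}\Big).
\end{equation}
The terms $l=3$ come from the conjugated position. There we used that $z_{k_1'}\bar z_{k_1}z_{k_2'}$ has the same $\pp$ and $\ee$ as $z_{k_2}\bar z_{k_3'}z_{k_3}$, and similarly after permuting the inputs.

By the resonance relations, $\prod_i(k_i-k_l')$ is independent of $l$. So, without the indicator, the sum in \eqref{tree} is proportional to $\sum_{i,l}(k_i-k_l')=0$. Subtracting this vanishing sum gives \eqref{h0}, and proves (iii).
\end{proof}

\section{Diffusion of the packet}\label{diff}
Let $G$ be the restriction of $\mathrm{const}+H_2+Z$ to $z'=0$, and let $G_0=G|_{\zeta=0}$. Write $\xi_k=\sqrt{I_k^*}\,e^{-i\vartheta_k}$ and $\zeta_k=\sqrt{I_k}\,e^{-i\vartheta_k}$. Then $G$ depends on the angles only through
\[
\varphi=\ell_*\cdot\vartheta,\qquad\psi_i=\ell_i\cdot\vartheta\quad(0\le i\le r).
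\]
When we use $(I,\psi)$, the vector $I/\Delta$ stays in a small neighbourhood of the set \eqref{path}. Put $A_i=2h_i^0\prod\sqrt{I_k}\simeq\lambda^{-2}\Delta^3$, the product being over the modes of step $i$.

\subsection{The pendulum}
Let $G_{\rm int}$ be the mean of $G_0$ in $\varphi$. The modes of the pendulum come in pairs with gaps $O(L)$. So Proposition \ref{coeff} gives, at $y=0$ and for $I^*\simeq\Delta_*$,
\begin{equation}\label{detune}
\ell_*\cdot\partial_{I^*}G_{\rm int}=O(LK^{-3})-\ell_*\cdot I^*+o(\Delta_*)=-\ell_*\cdot I^*+o(\Delta_*).
\end{equation}
Choose $\bar I\in\Delta_*[1,2]^6$ where this vanishes. Let $\Omega_k'=\Omega_k-k^2$ be evaluated on $\T$. By avoiding boundedly many thin slabs, we can also require
\begin{equation}\label{slab}
|\nu\cdot(\Omega'-\bar I)+\Omega_a'-\Omega_b'|\gtrsim\Delta_* .
\end{equation}
Here $a=b$ or $a,b\in S'$, and $\nu\in\Z^6\setminus\Z\ell_*$ has length at most a large constant depending on $q$.

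Write $I^*=\bar I+p\ell_*+I'$, where $I'$ vanishes at one fixed mode. Then $p$ is conjugate to $\varphi$, and $I'\in\R^5$ is conjugate to the other five angles $\vartheta'$. Both $y$ and $I'$ are conserved by $G$. Put
\[
A=2h_*^0\prod\bar I_k^{1/2}\simeq K^{-2}\Delta_*^3,\qquad p=\sqrt A\,\tilde p .
\]
Since $\Delta_*^4=o(A)$, we have at $y=I'=0$
\[
G_0=\mathrm{const}+A\big(-3\tilde p^2+\cos\varphi+o(1)\big),
\]
holomorphically on bounded sets. So $G_0$ has a saddle $(p_*,\varphi_*)$ near $(0,\pi)$, with exponent $\Lambda_*\simeq\sqrt A$ and two homoclinic loops. From now on $[\C]$ is taken at level 1, and $\C_*$ is its value at the saddle.

\begin{lem}\label{loop}
We have $\C_*\gtrsim\Delta_*^2$. Along one of the two loops,
\[
\Theta:=\int_\R([\C]-\C_*)\,dt\gtrsim\sqrt A .
\]
\end{lem}
\begin{proof}
Let $k\ne l$ be modes of the pendulum. By (G1), \eqref{fk} and Step 2 above, the Fourier coefficient of $|U_1|^2$ at $k-l$ is $\xi_k\bar\xi_l(1+o(1))$. So $\C\gtrsim\Delta_*^2$ for all values of the angles. Its average satisfies the same bound.

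Next, \eqref{gauged} gives $\mathrm{Re}(i\partial_tu|u)=H+\frac12(\C-Q^2)$ on the background. Since the coordinates are symplectic, the form $\mathrm{Re}(i\,du|u)$ restricts there to
\[
(y+y^0)\cdot d\theta+I^*\cdot d\vartheta+df,
\]
where $y^0$ depends only on $\T$. Set $\mathcal E=(y+y^0)\cdot\partial_y+I^*\cdot\partial_{I^*}$. Then
\[
[\C]=2\mathcal EG_0-2G_0+Q^2+2X[f].
\]
The last three terms do not contribute to $\Theta$. By Proposition \ref{coeff} (ii) and (iii), there is a real $b$ such that
\[
\mathcal EG_0=\mathrm{const}+b(p-p_*)+A\big(-6\tilde p^2+3\cos\varphi+o(1)\big).
\]
On the limiting loops, $1+\cos\varphi=3\tilde p^2$ and $\dot\varphi=-6p$. Hence
\[
\Theta=\pm\tfrac{2\pi}3b\,(1+o(1))+(c+o(1))\sqrt A
\]
with an absolute constant $c>0$. The two signs correspond to the two loops. Choose the loop for which the first term is nonnegative.
\end{proof}

Let $v=(v^+,v^-)$ be linear symplectic coordinates centred at the saddle, in which the quadratic part of $G_0$ is $\Lambda_*v^+v^-$. We arrange that the chosen loop leaves along $v^+>0$. Put
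\[
\rho=\Delta/\sigma=\sigma\lambda^{-2}.
\]

\subsection{The normal form at the saddle and the new torus}
\begin{prop}\label{second}
On the region $|y|+|I'|+|v|^2+|\zeta|^2+\|z'\|_{\ell^1}^2\lesssim\Delta$ there are coordinates, marked by hats and preserving $\{z'=0\}$, in which
\[
H=F+\sum\hat\Omega_k|\hat z_k|^2+\sum\hat\Lambda_i\hat w_i^+\hat w_i^-+O(\hat z'^3)+\text{negligible}.
\]
The sums are over exterior variables. The functions $F,\hat\Omega_k,\hat\Lambda_i$ depend only on $\hat v^+\hat v^-$ and on the actions $(\hat y,\hat I',\hat I)$. Moreover:
\begin{itemize}
\item[(a)] Up to $o(1)$, the Hessian of $F$ in the actions is block diagonal. Its blocks are the twist of $\T$, a fixed negative definite matrix, and $-\mathrm{Id}$. The gradients of the $\hat\Omega_k$ in the actions are bounded independently of $k,q,L$. They are $o(1)$ for $k\in S'$.
\item[(b)] On $z'=0$, we have $\hat y=y$, $\hat I'=I'$, $\hat v=v+\tO(\Delta)$, $\hat\psi=\psi+o(1)$ and $\hat I-I\in\mathrm{span}(\ell_i)$. If also $y=I'=0$ and $|v|\lesssim\rho$, then
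\begin{equation}\label{dress}
\hat I=I+\Xi(I,\psi)+\tO(\rho\Delta^3),\qquad\Xi=\sum_i\frac{A_i\cos\psi_i}{\gamma_i\C_*}\,\ell_i+\tO(\sigma^2\Delta^3).
\end{equation}
The last estimate is holomorphic in $(I/\Delta,\psi)$.
\item[(c)] To first order in $z'$, each $w_i^\pm$ and each exterior $z_k$ with $k\notin S'$ is multiplied by $1+o(1)$.
\end{itemize}
\end{prop}
\begin{proof}
All generators below have degree $0$ or $2$ in $z'$. So the terms $O(z'^3)$ keep their form and can be ignored. The generators conserve mass, momentum and $\sum k^2|z_k|^2$, so the integer parts of their divisors cancel.

\emph{First transformation.} At the saddle, with $y=I'=\zeta=0$, the off-diagonal part of $B$ is a finite matrix. It is a trigonometric polynomial in $\vartheta'$, of size $O(\Delta_*^2)$ and with zero mean. By Proposition \ref{coeff} (ii) and \eqref{slab}, its divisors are $\gtrsim\Delta_*$. Each averaging step therefore gains a factor $O(\Delta_*)$. After $q$ steps, the part of order $2$ at the saddle is diagonal and constant, up to a negligible error.

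\emph{Second transformation.} Expand in $(y,I',v,\zeta,z')$, counting $y$ and $I'$ twice. Remove the monomials of orders $3,\dots,q$ which depend on $\vartheta'$ or have unequal powers of $v^+$ and $v^-$. Their divisors are $\gtrsim\min(\Delta_*,\Lambda_*)$. The coefficients of order $l$ are $O(L^{Cl})$, with $C$ independent of $\beta$ and $q$.

On $z'=0$, each generator is independent of $\vartheta'$ and contains a factor $v^\pm$. Those depending on $\psi$ have degree at least $6$ in $\zeta$. So $v$ moves by $\tO(\Delta)$. For $|v|\lesssim\rho$, $\psi$ moves by $\tO(\rho)$ and $I$ by $\tO(\rho\Delta^3)$. The six-wave coefficients at the saddle are unchanged.

\emph{Third transformation.} The unwanted monomials that remain have order at least $6$. A term $X[f]$ vanishes at the saddle. So Proposition \ref{coeff} (i) and (G2) show that their divisors have modulus $\simeq\C_*\lambda^{-2}$. Remove them up to order $q$.

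By induction, the coefficients of order $l\ge4$ are $O(L^{Cl}\lambda^{l-4})$ in the Hamiltonian and $O(L^{Cl}\lambda^{l-2})$ in the generators. Since $\lambda\sqrt\Delta=\sigma$, the remainder is negligible and (c) holds. On $z'=0$, the unwanted terms of order $6$ have coefficients $O(\lambda^{-2})$. The same induction then gives the better bound $O(L^{Cl}\lambda^{l-6})$ for the generators there. The generator of order $6$ produces the main term of $\Xi$, with relative error $\tO(\lambda^{-1})$. The others have order at least $8$ and contribute $\tO(\sigma^2\Delta^3)$. This proves (b).

For (a), it suffices to consider the terms of order $4$, since the higher ones contribute $o(1)$. They are obtained by evaluating $G$ and the diagonal of $B$ at the saddle, regarded as a function of the actions. We have
\[
\partial_p^2G=-6+o(1),\qquad\partial_\varphi^2G\simeq A,\qquad\partial_\varphi B=O(\Delta_*^2).
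\]
The derivatives of $\partial_\varphi G$ in $p$ and in the actions are $O(A/\Delta_*)=o(\sqrt A)$. For the actions of the packet, this uses Proposition \ref{coeff} (i). So the elimination of $\varphi$ contributes $o(1)$. The elimination of $p$ replaces $-\frac12|I'|^2$ by $-\frac12\mathrm{dist}(I',\R\ell_*)^2$. Now (a) follows from Proposition \ref{coeff} (i) and (ii).
\end{proof}

Put $I^0=\Delta\,\iota(1,0)$.

\begin{prop}\label{newtorus}
There is an admissible torus $\T'$, with hyperbolic variables $(\hat w^\pm,\hat v^\pm)$, negligibly close in $H^s$ to
\[
\{\hat y=\hat I'=\hat v=\hat z'=0,\ \hat I=I^0\}.
\]
Its coordinates differ negligibly from the hatted ones, and its constants in Lemma \ref{fibre} are moderate.
\end{prop}
\begin{proof}
Use action-angle variables for the packet. Expand the actions around $(0,0,I^0)+\alpha$. This gives the form required in Proposition \ref{kam}, with $M$ moderate and $\epsilon$ negligible. We check the hypothesis on the divisors.

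A divisor with unbalanced hyperbolic factors has imaginary part $\gtrsim\Lambda_*$. By Proposition \ref{second} (a), the gradient of $\nu\cdot\omega$ has size $\gtrsim|\nu|$, where $\nu$ now refers to all the angles. This settles the numbers $\nu\cdot\omega+j$. It also settles all divisors with $|\nu|\ge q_0$, where $q_0$ is independent of $q$.

Take $q>q_0+2$. For $0<|\nu|<q_0$, the monomial is one of those considered in Proposition \ref{birk}. If it is nonresonant, its divisor is $\gtrsim1$, since the frequencies have moved by $o(1)$. If it is resonant, its normal frequencies cancel or have indices in $S'$. Its gradient is then $\gtrsim|\nu|$. The gradients are almost constant on a ball of moderately small radius, so Proposition \ref{kam} applies.

The twist is invertible by Proposition \ref{second} (a). Property (A2) follows from part (c), since $\partial u_k/\partial z_k=1+O(1/k)$ on $\T$.
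\end{proof}

\subsection{One turn around the separatrix}
Choose a negligible $\delta$ such that all negligible errors met so far are at most $\delta^2$. Consider a solution on a time interval of moderate length. Suppose that $|y|+|\xi|^2\lesssim\Delta_*$, $I\lesssim\Delta$ and $|w^+|\lesssim\delta$ on this interval. Suppose also that the other components of $z'$ are initially bounded in $H^s$ by $\delta^2$ times a moderate factor.

The part of $B$ acting on the $z_k$ is Hermitian, and diagonal outside $S'$. It therefore preserves the $\ell^2$ norm with weight $\max(\langle k\rangle,\max S')^s$, which is equivalent to the $H^s$ norm up to a moderate factor. The variables $w^-$ are contracted. A bootstrap using \eqref{tame} and \eqref{normal} gives the following, where $O_m(\delta^2)$ means $\delta^2$ times a moderate factor:
\begin{equation}\label{errors}
\begin{gathered}
\text{the components of $z'$ other than $w^+$ remain $O_m(\delta^2)$ in $H^s$;}\\
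\dot w_i^+=(\Lambda_i+o(1))w_i^++O_m(\delta^2);\\
(y,\xi,\zeta)\text{ follows the vector field of $G$ up to }O_m(\delta^2).
\end{gathered}
\end{equation}
The same argument allows $w^+,\xi,\zeta$ to jump within these bounds.

From now on, the hatted variables are functions of $(y,\xi,\zeta)$ alone, defined by setting $z'=0$. If $y$, $I'$ and the component of $\hat I-I^0$ orthogonal to the $\ell_i$ are initially negligible, they remain so. Up to that component, we write
\[
\hat I=I^0+\sum_{i=0}^rJ_i\ell_i .
\]
Put $D_i=A_i\Theta/\C_*$. These numbers are positive and mutually comparable, and $D_i^{-1}=\tO(\lambda^2\Delta^{-3})$.

\begin{lem}\label{turn}
In this situation, suppose that $\hat v^+=\rho$ and $|\hat v^-|\le\Delta$ at some time. After a time $\tO(1)$, the solution crosses $|\hat v^-|=\rho$ transversally, with $\hat v^+=\tO(\Delta)$. In the meantime $\hat\psi$ changes by $o(1)$, and $J_i$ changes by
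\[
-D_i(\sin\hat\psi_i+o(1)).
\]
\end{lem}
\begin{proof}
By Proposition \ref{coeff},
\[
\dot I=\sum_iA_i\sin\psi_i\,\ell_i+\tO(\sigma^2\lambda^{-2}\Delta^3),\qquad\dot\psi_i=\gamma_i[\C]+\tO(\sigma^2\lambda^{-2}).
\]
Freeze $(I,\psi)$ at their initial values in $G$. Up to a constant, the resulting Hamiltonian in $(p,\varphi)$ is $\tO(\Delta)$-close to $G_0$. For times $\tO(1)$, its vector field differs from the true one by $\tO(\Delta^3)$. So its value, measured from its own saddle, remains $\tO(\Delta\rho)$.

Outside a neighbourhood of the saddle of size $\simeq\rho$, the solution therefore stays within $\tO(\Delta)=o(\rho)$ of the loop. It moves along the loop with relative error $\tO(\Delta/\rho)=\tO(\sigma)$ in speed. Hence it returns as stated, after a time $T_1=\tO(1)$, and
\[
\int[\C]\,dt=\C_*T_1+\Theta+\tO(\sigma).
\]
The increment of $\psi_i$ is thus $\gamma_i(\C_*T_1+\Theta)+\tO(\sigma\lambda^{-2})$. Up to $\tO(\sigma\lambda^{-2}\Delta^3)$, the increments of $I$ and of $\Xi$ are
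\[
T_1\sum_iA_i\sin\psi_i\,\ell_i\qquad\text{and}\qquad-\Big(T_1+\frac\Theta{\C_*}\Big)\sum_iA_i\sin\psi_i\,\ell_i .
\]
Add them and use \eqref{dress}. The total error is $\tO(\sigma\lambda^{-2}\Delta^3)=o(D_i)$.
\end{proof}

\subsection{End of the proof of Proposition \ref{stage}}
We build a family of trajectories with jumps, indexed by a finite-dimensional box. We then find a member of the family without jumps.

\medskip\noindent\emph{The itinerary.} Let $F(J)$ be the value of $F$ at $y=I'=\hat v=0$. Then $\partial_iF=\gamma_i\C_*(1+o(1))$. Its Hessian is $-(\ell_i\cdot\ell_j)+o(1)$, which is negative definite. By the choice of the reservoir, the level set $F=F(0)$ contains a curve
\[
J_1=\dots=J_r=-t\Delta,\qquad|J_0|\le\Delta,\qquad0\le t\le1 .
\]
Let $D$ be the minimum of the $D_i$ along it. Choose points $\bar J^0=0,\bar J^1,\dots,\bar J^{j_*}$ from one end of the curve to the other, with $|\bar J^j-\bar J^{j-1}|\le D/2$ and $j_*$ moderate.

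The Hessian is definite and $\nabla F\ne0$. So the map $(J,t)\mapsto(F(J),t\nabla F(J))$ is a local diffeomorphism at $(\bar J^j,1)$, with moderate bounds. Let $T$ be a large power of $L$, independent of $q$. For $j\ge1$, choose $n^j\in\Z^{r+1}$ nearest to $T\nabla F(\bar J^j)/2\pi$. For $|e|\le1/T$ and $\phi\in[-10,10]^{r+1}$, the equations
\begin{equation}\label{wait}
F(J)=F(0)+e,\qquad\tau\nabla F(J)=2\pi n^j+\phi
\end{equation}
have a continuous solution $J^j(e,\phi)=\bar J^j+o(D)$, $\tau^j(e,\phi)=T(1+o(1))$.

\medskip\noindent\emph{The trajectories with jumps.} The first unknowns are $\phi^0\in[-10,10]^{r+1}$ and $a\in[-2\delta,2\delta]^d$. Take a point of $\T'$, depending continuously on $\phi^0$, whose angles $\psi$ equal $\phi^0$. Start at time $0$ on its unstable fibre, with unstable coordinates $(a,\delta)$. By Lemma \ref{fibre} and Propositions \ref{second} and \ref{newtorus}, the initial point has
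\[
w^+=a+o(\delta),\qquad\hat v^+=\delta+o(\delta),\qquad\hat\psi=\phi^0+o(1).
\]
The variables $y,I',J,\hat v^-$ and the rest of $z'$ are $O_m(\delta^2)$.

Cycle $j=1,\dots,j_*$ has unknowns $\psi^j\in[-\frac\pi2,\frac\pi2]^{r+1}$ and $(e^j,\phi^j)$ as in \eqref{wait}. It has three phases.
\begin{enumerate}
\item Follow the flow until $\hat v^+=\rho$, which takes a time $\tO(1)$. Reset $\hat\psi$ to $\psi^j$.
\item Make one turn, as in Lemma \ref{turn}. Reset $J$ to $J^j(e^j,\phi^j)$.
\item Follow the flow for the time $\tau^j(e^j,\phi^j)$, divided into a fixed number of equal pieces of length at most $1$. At the start of each piece, reset $\hat v^+$ to a new unknown in $[-\delta,\delta]$. At the end of the phase, reset $\hat v^+$ to $\delta$.
\end{enumerate}
In the last cycle we fix $\phi^{j_*}=0$, and phase 3 lasts until the fixed time $3j_*T$. Independently of the phases, $w^+$ is reset at each integer time $0\le t<3j_*T$ to a new unknown in $[-\delta,\delta]^d$. At the final time it is reset to $0$.

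A reset leaves the other coordinates unchanged. By \eqref{errors} and Lemma \ref{turn}, the construction is defined on the whole box of unknowns. In particular, $\hat v^-$ decays to a negligible value during each phase 3. All crossings are transversal, and resets of $w^+$ commute with the other resets. So the functions defined next are continuous.

\medskip\noindent\emph{Removing the jumps.} We attach a function to each unknown.
\begin{itemize}
\item To $a$, and to each unknown value of $w^+$ or $\hat v^+$, attach the value of that variable just before its next reset, minus its value just after. The vector field points outward where $|w_i^+|\ge\delta$ or $|\hat v^+|\ge\delta$.
\item To $\phi^{j-1}$, attach the lifted value of $\hat\psi$ at the end of phase 1 of cycle $j$, minus $\psi^j+2\pi n^{j-1}$. With $\psi^0=n^0=0$, this equals $\phi^{j-1}+\psi^{j-1}-\psi^j+o(1)$, by \eqref{wait}.
\item To $\psi^j$, attach the jump of $J$ at the end of phase 2. By Lemma \ref{turn}, its component $i$ is $\bar J_i^j-\bar J_i^{j-1}+D_i(\sin\psi_i^j+o(1))$.
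\item To $e^j$, attach the mean of $H-H(\T')$ over phase 3. It equals $e^j$ up to a negligible error.
\end{itemize}
Each scalar function is $\ge0$ on the face where its own unknown is maximal, and $\le0$ on the opposite face. By the Poincar\'e--Miranda theorem, these functions have a common zero.

At this zero, the only possible jumps are those of $\hat v^+$ between phases 2 and 3. The initial point lies on an unstable fibre of $\T'$, so its energy is $H(\T')$. By the equations attached to the $e^j$, the energy is $H(\T')$ on both sides of each remaining jump. On the section $|\hat v^-|=\rho$, however,
\[
\partial H/\partial\hat v^+=\Lambda_*\hat v^-(1+o(1))\ne0 .
\]
So these jumps vanish too. We have found a true solution $\tilde u\in W^u(\T')$. Translate time so that its final time is $0$.

\medskip\noindent\emph{The norms.} For all $t\le0$, the variables $y$ and $z'$ are negligible, and $\|\xi\|_{H^s}^2\lesssim K^{2s}\Delta_*=o(1)$. By \eqref{weight}, $\|\zeta\|_{H^s}^2\le1+\eta^2/4+o(1)$. At time $0$ we have $\|\zeta\|_{H^s}^2\le\eta^2/4+o(1)$. All these variables are $o(1)$ in $\ell^1$. By \eqref{tame}, returning to the original coordinates of $\T$ changes $z$ by $o(1)$ in $H^s$. This proves the three bounds of Proposition \ref{stage}.

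Finally, let $N=\lambda c_r$ be the top mode of the packet, where $c_r$ is close to $1$. On $\T'$ we have $|\zeta_N|^2\ge(1+o(1))\Delta$. By conservation of momentum and \eqref{fk}, $u_N=\zeta_N+o(\sqrt\Delta)$. So $N^s|u_N|>\frac12$ on $\T'$ for large $L$. This completes the proofs of Proposition \ref{stage} and Theorem \ref{main}.\qed

\section{Comparison to the NLS equation}\label{comparison}
The decisive use of the projector is the indicator in \eqref{tree}. For NLS it is absent, and the sum vanishes, as integrability predicts. The projector deletes the interactions which pass through a negative frequency. The deleted terms all have the same sign, so they leave the positive coefficient \eqref{h0}. This coefficient creates both the separatrix of the pendulum and the displacements $D_i$ of the packet.

The condition $s>1$ is necessary, by conservation of mass and energy. The condition $s<\frac32$ comes from \eqref{detune}. The earlier stages shift the frequency of a high mode $k$ by about $[\C]k^{-2}$, which detunes our pendulum by $O(LK^{-3})$. We compensate with actions slightly larger than this. Such actions are small in $H^s$ only if $s<\frac32$. We do not know whether \eqref{eq} has unbounded trajectories with smoother data.

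\section{Appendix}
We prove Proposition \ref{kam} by the usual quadratic scheme; compare \cite{P1}. Only one torus is needed, so nested balls replace the Cantor set of parameters.

The \emph{jet} of a function consists of its terms of order $\le2$ and its terms of order $3$ which contain $y$. Let $c_1=c_1(n,d)$ be small, and put
\[
\epsilon_j=\epsilon^{(3/2)^j},\qquad T_j=\epsilon_j^{-c_1},\qquad\rho_j=T_j^{-6n-36},\qquad\varrho_j=\frac{1+2^{-j}}{2M}.
\]
If $c$ is small enough, then $T_{-1}\ge M^{10}$. Let $\mathcal B_{-1}$ be the complex ball of radius $\rho_{-1}$ centred at $0$.

Suppose that, on a complex ball $\mathcal B_{j-1}$ with real centre and radius $\rho_{j-1}$, the Hamiltonian is $H_{2,j}+P_j+R_j$ up to a constant. Here $P_j$ has zero jet, $\|P_j\|_{\varrho_j}\le2M$, and $R_j$ is a jet with $\|R_j\|_{\varrho_j}\le\epsilon_j$. Suppose also that each step $i<j$ changed the frequencies by at most $\epsilon_i^{3/4}$ on $\mathcal B_i$. By Cauchy's estimate, the lower bounds on derivatives of divisors persist on $\frac12\mathcal B_{j-1}$, up to a factor $\frac12$.

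In the first alternative of the hypothesis, a lower bound $|\mathcal D|\ge1/M$ persists for $|\nu|\le T_0$. It also persists when it is a bound on $\mathrm{Im}\,\mathcal D$. For $|\nu|>T_0$ we use the derivative of $\mathrm{Re}\,\mathcal D$ instead. Indeed, by Dirichlet's theorem, some nonzero multiple of $\nu\cdot\omega(0)$ is within less than $1/M$ of an integer. The hypothesis for that multiple gives $|\partial_e(\nu\cdot\omega)|\ge|\nu|/M$ for some $e$. This dominates the gradients of the normal frequencies, which are $O(M^2)$.

\medskip\noindent\emph{Choice of the next ball.} Consider invariant monomials with $|\nu|\le T_j$. For the factors $z_a$, $z_aw_i^\pm$ and $z_az_b$, momentum bounds the indices by $MT_j$. For $z_a\bar z_b$ with $a\ne b$, we have $|a^2-b^2|\ge a+b$. So the divisor exceeds $1$ unless $a+b\lesssim MT_j$. For $a=b$, the divisor is $\nu\cdot\omega$. Hence at most $T_j^{n+4}$ of the numbers in (A3) with $|\nu|\le T_j$ can be smaller than $1$.

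Each of them is smaller than $T_j^4\rho_j$ on a subset of the real ball $\frac14\mathcal B_{j-1}$ of relative measure
\[
O(MT_j^4\rho_j/\rho_{j-1})=O(MT_j^{-2n-8}).
\]
Choose a point outside all these subsets. Let $\mathcal B_j$ be the complex ball of radius $\rho_j$ around it. The gradients of these numbers are at most $T_j^2$, so their moduli are at least $2\rho_j$ on $\mathcal B_j$.

\medskip\noindent\emph{The homological equation.} We seek a jet $\chi$, with harmonics $|\nu|\le T_j$, such that the jet of
\[
R_j+\{H_{2,j}+P_j,\chi\}
\]
contains only the terms $1$, $y_i$, $|z_k|^2$, $w_i^+w_i^-$ and harmonics $|\nu|>T_j$. The bracket with $H_{2,j}$ is diagonal on monomials, and the bracket with $P_j$ raises the order. So we can solve successively at orders $0,1,2,3$. By \eqref{bracket}, $\|\chi\|\le T_j^C\epsilon_j$ on a slightly smaller domain, with $C=C(n,d)$.

Apply the time-one flow of $\chi$. The new jet error is at most
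\[
T_j^C\big(\epsilon_j^2+e^{-T_j2^{-j}/(CM)}\big)\le\epsilon_{j+1},
\]
provided that $c_1$, and then $c$, are small. The coordinates, the frequencies and $P_j$ change by at most $\epsilon_j^{3/4}$. Invariance and reality are preserved. This closes the induction.

The balls shrink to a real point $\alpha$ with $|\alpha|\le\rho_{-1}$. The transformations converge in $\|\cdot\|_{1/2M}$. The limiting numbers in (A3) with $|\nu|\le T_j$ have modulus at least $\rho_j$. Since $T_j=T_{j-1}^{3/2}$, this gives (A3).\qed

\end{document}
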